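\documentclass[12pt,a4paper,leqno]{article}

\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{definition}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{definition}[equation]{Definition}

\renewcommand{\Re}{\operatorname{Re}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\mes}{mes}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Iso}{Iso}
\DeclareMathOperator{\Var}{Var}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\M}{\mathbb M}
\newcommand{\Ex}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\W}{\mathcal W}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fE}{\mathfrak E}
\newcommand{\One}{\mathbf 1}
\newcommand{\ot}{\otimes}
\newcommand{\op}{\mathrm{op}}
\newcommand{\eps}{\varepsilon}
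\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\renewcommand{\phi}{\varphi}

\begin{document}

\title{Isomorphism of Product Systems Is Complete}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Isomorphism of product systems (equivalently, cocycle conjugacy of
$E_0$-semigroups) is a complete orbit equivalence relation. It remains so
within each of the types $II_0,II_1,\dots,II_\infty$ and $III$, for symmetric
and asymmetric systems alike. On the way, every Polish group is shown to be a
quotient of a closed subgroup of the unitary group, which answers a question
of A.~Kechris.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

\hfill\parbox{9cm}{%
\dots the classification of $E_0$-semigroups up to cocycle conjugacy should
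begin with a systematic development of a general theory of continuous tensor
products of Hilbert spaces\dots\\
\mbox{}\hfill W.~Arveson \cite{Ar02}}

\medskip

Arveson \cite{Ar89} proved that product systems classify $E_0$-semigroups up
to cocycle conjugacy, and that a system of type $I$ is determined by its
index. The first examples of other types are due to Powers
\cite{Po87,Po99}. Tsirelson \cite{Ts03} constructed a continuum of mutually
non-isomorphic systems of type $II_0$, symmetric as well as asymmetric, and a
continuum of type $III$. More examples and invariants were found by Liebscher
\cite{Li09}, Bhat and Srinivasan \cite{BS05}, Izumi and Srinivasan
\cite{IS08}, and recently Floricel \cite{Fl26}. No larger cardinality is
possible. However, a count says little about Arveson's problem of finding
complete invariants \cite[Sect.~3]{Ar02}, since a continuum of classes might
be labelled by one real parameter. The appropriate scale is Borel
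reducibility (Sect.~1). As far as we know, the place of product systems on
this scale has not been determined before.

Main results: Isomorphism of product systems is reducible to the orbit
equivalence relation of a Polish group action (Theorem \ref{upper}).
Conversely, \emph{every} such relation is reducible to isomorphism of product
systems of any prescribed type other than $I$, symmetric or asymmetric at
will (Theorem \ref{main}). Thus each of these classes is exactly as hard to
classify as all product systems, or all separable $C^*$-algebras. In
particular, isomorphism is not a Borel relation, and countable structures
cannot serve as complete invariants (Corollary \ref{conseq}). A by-product is
Corollary \ref{kechris}: every Polish group is a quotient of a closed
subgroup of the unitary group. Kechris asked whether this is so (see
\cite{Us08}); the abelian case is due to Gao and Pestov \cite{GP03}. The
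unitary group therefore induces a complete orbit equivalence relation. A
different non-universal group with that property was exhibited by Ding, Li
and Peng \cite{DLP26}.

Main ingredients: A Fra\"\i ss\'e limit of median graphs, which turns orbits
of a Polish group into arrangements of hyperplanes in a Hilbert space
(Sect.~3--4); the relevance of subsets of $L_1$ to Kechris' question was
pointed out by Uspenskij \cite{Us08}. Infinite tensor products of squeezed
states, which turn arrangements into product systems (Sect.~5). Liebscher's
idea \cite[Sect.~6]{Li09} of running a product system along the local time of
a random set (Sect.~6). Tsirelson's spectral sets, infinitesimal sequences
and off-white noises \cite{Ts03}, which allow us to cancel a tensor factor of
type $I$ or $III$ (Sect.~7).

\section{Basic notions}

All Hilbert spaces are separable, and complex unless declared real. We put
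$H=\ell_2$. A \emph{Borel field} of Hilbert spaces over a standard Borel
space is specified by a sequence of sections, total in every fibre, whose
inner products are Borel functions. A field of constant dimension is
trivialized by the Gram--Schmidt process. Countable sums, tensor products and
direct integrals (over a fixed measure) of Borel fields are Borel fields.

A \emph{product system} $E$ is a Borel field $(E_t)_{t>0}$ of nonzero Hilbert
spaces with a Borel associative multiplication such that $x\ot y\mapsto xy$
is a unitary operator $E_s\ot E_t\to E_{s+t}$. We use this operator to
identify the two spaces. An \emph{embedding} $V:E\to E'$ is a Borel family of
isometries $V_t:E_t\to E'_t$ with $V_{s+t}=V_s\ot V_t$. An
\emph{isomorphism} is an embedding consisting of unitaries. A \emph{unit} is
a nonzero Borel section with $x_{s+t}=x_sx_t$. The system is of type $I$ if
products of units span all its fibres, of type $III$ if it has no units, and
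of type $II$ otherwise. In the symbol $II_n$, the number
$n\in\{0,1,\dots,\infty\}$ is the index; it depends only on the subsystem
generated by the units. The trivial system $E_t=\C$ is admitted and has index
$0$. The opposite system $E^\op$ has the same fibres and the reversed
multiplication, and $E$ is \emph{symmetric} if $E\cong E^\op$. For all this
see \cite{Ar03}.

A \emph{Borel family} $(E^y)_{y\in Y}$ of product systems is a Borel field
over $Y\times(0,\infty)$ with a jointly Borel multiplication that makes each
$E^y$ a product system.

Let $\fE$ be the set of all $E_0$-semigroups $\alpha$ on $\B(H)$, with the
$\sigma$-field generated by the matrix coefficients of the operators
$\alpha_t(A)$. The product system of $\alpha$ has the fibres
$\{x\in\B(H):\alpha_t(A)x=xA\text{ for all }A\}$. Two semigroups are cocycle
conjugate if and only if their product systems are isomorphic
\cite{Ar89,Ar03}. The next lemma shows that the two languages agree also on
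the Borel level.

\begin{lemma}\label{param}
(a) $\fE$ is a standard Borel space, and the product systems of its elements
form a Borel family.

(b) For every Borel family $(E^y)_{y\in Y}$ there is a Borel map
$y\mapsto\alpha^y\in\fE$ such that the product system of $\alpha^y$ is
isomorphic to $E^y$.
\end{lemma}

\begin{proof}
(a) Let $(\eta_i)$ be the basis of $H$ and $e_{ij}$ the matrix units. A
semigroup is determined by the functions $f_{ij}(t)=\alpha_t(e_{ij})$. They
belong to the Polish space of strongly$^*$ continuous maps from $[0,\infty)$
to the unit ball of $\B(H)$. A family $(f_{ij})$ of such maps comes from a
semigroup if and only if three Borel conditions hold. First, the $f_{ij}(t)$
are matrix units for each $t$, and $f_{ij}(0)=e_{ij}$. Second,
$\sum_if_{ii}(t)=\One$ strongly, locally uniformly in $t$; uniformity is
necessary by Dini's theorem. Third, the normal endomorphisms $\alpha_t$ so
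defined satisfy $\alpha_s(f_{ij}(t))=f_{ij}(s+t)$ for rational $s,t$. Indeed,
the second condition makes $\alpha_t(A)$ weakly continuous in $t$ for every
$A$, and so the semigroup law extends to real $s,t$.

The map $x\mapsto x\eta_1$ identifies the fibre of the product system with
$\alpha_t(e_{11})H$. Hence the operators $x_k$ given by
$x_k\eta_i=\alpha_t(e_{i1})\eta_k$ form a total sequence of sections. Their
inner products, and those of their products, are Borel in $\alpha$ and the
time variables.

(b) We follow Skeide \cite{Sk06}. Choose a Borel section of unit vectors
$e\in E_1=E^y_1$, and put
\[
L=\Big(\int_{(0,1]}^\oplus E_s\,ds\Big)\ot\bigotimes_{n\ge1}(E_1,e)\,.
\]
Given $t>0$ and $s\in(0,1]$, write $t+s=r+n$ with $r\in(0,1]$ and an integer
$n\ge0$. Then $E_t\ot E_s=E_r\ot E_1^{\ot n}$, and we place the $n$ copies of
$E_1$ at the front of the infinite product. The map $s\mapsto r$ preserves
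Lebesgue measure, so we get unitaries $w_t:E_t\ot L\to L$. They are Borel in
$(y,t)$ and satisfy $w_{s+t}=w_s(\One\ot w_t)$. Thus
$\alpha_t(A)=w_t(\One\ot A)w_t^*$ is a measurable, hence continuous
\cite[Sect.~2.3]{Ar03}, semigroup. The map $x\mapsto w_t(x\ot\cdot)$
identifies $E$ with its product system. It remains to trivialize the field of
the infinite-dimensional spaces $L$.
\end{proof}

An equivalence relation $R$ on a standard Borel space is \emph{Borel
reducible} to another one, $R'$, if there is a Borel map $f$ such that
$yRy'\Leftrightarrow f(y)R'f(y')$. An \emph{orbit equivalence relation} is
one induced by a Borel action of a Polish group. Every such action is Borel
isomorphic to a continuous action on a Polish space \cite[Sect.~5.2]{BK96}. A
relation is a \emph{complete orbit equivalence relation} if it is reducible
to an orbit equivalence relation, and all orbit equivalence relations are
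reducible to it.

\begin{definition}\label{complete}
A class of product systems is \emph{complete} if for every orbit equivalence
relation $R$ on a space $Y$ there is a Borel family $(E^y)_{y\in Y}$ within
the class such that $yRy'\Leftrightarrow E^y\cong E^{y'}$.
\end{definition}

\section{An upper bound}

We begin by removing null sets; the lemma will be used again in Sect.~7.

\begin{lemma}\label{ae}
Let $v(t):E_t\to E'_t$ be a Borel family of unitaries, defined for almost all
$t$, with $v(s+t)=v(s)\ot v(t)$ for almost all $(s,t)$. Then there is an
isomorphism $\theta:E\to E'$ such that $\theta_t=v(t)$ for almost all $t$.
\end{lemma}

\begin{proof}
Fix $t>0$. For almost all $r<s<t$,
\[
v(s)\ot v(t-s)=v(r)\ot v(s-r)\ot v(t-s)=v(r)\ot v(t-r)\,.
\]
So $v(s)\ot v(t-s)$ has the same value $\theta_t$ for almost all
$s\in(0,t)$. Being an average over $s$, the operator $\theta_t$ is Borel in
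$t$. By Fubini's theorem it equals $v(t)$ for almost all $t$. Finally, for
all $s,t$ and almost all $(a,b)\in(0,s)\times(0,t)$,
\[
\theta_s\ot\theta_t=v(a)\ot v(s-a)\ot v(b)\ot v(t-b)
=v(a)\ot v(s+t-a)=\theta_{s+t}\,. \qedhere
\]
\end{proof}

\begin{theorem}\label{upper}
Cocycle conjugacy on $\fE$ is Borel reducible to an orbit equivalence
relation of the unitary group $U(H)$.
\end{theorem}

\begin{proof}
Given a product system $E$, put $L=\int_{(0,\infty)}^\oplus E_t\,dt$ and
define contractions $D:L\to L$ and $M:L\ot L\to L$ by
\[
(Df)(t)=e^{-t}f(t)\,,\qquad
M(f\ot g)(t)=e^{-t}\int_0^tf(s)g(t-s)\,ds\,.
\]
(The Cauchy--Schwarz inequality gives $\|M\|^2\le\sup_tte^{-2t}\le1$.) By
Lemma \ref{param}(a), after trivializing $L$, the pair $(D,M)$ is a Borel
function of $\alpha\in\fE$. Its values lie in the product of two operator
balls, on which $U(H)$ acts continuously for the weak operator topology.

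Isomorphic systems give unitarily equivalent pairs. Conversely, let a unitary
$V$ send $(D,M)$ to $(D',M')$. Since $D$ generates the diagonal algebra,
$V=\int^\oplus v(t)\,dt$ with unitary $v(t)$. Apply the relation
$VM=M'(V\ot V)$ to $(\One_If)\ot g$, where $I$ runs over rational intervals
and $f,g$ over a total sequence of square integrable sections. We get
$v(s+t)=v(s)\ot v(t)$ almost everywhere, and Lemma \ref{ae} applies.
\end{proof}

\section{Median graphs over a Polish group}

Fix a Polish group $G$, a compatible left-invariant metric $d$, and a
countable dense subgroup $G_0$. The completion $\hat G$ of $(G,d)$ contains
$G$ as a dense $G_\delta$ set, and left translations extend to a continuous
isometric action of $G$ on $\hat G$. Our aim is to lift these translations to
permutations of coordinates in an affine Hilbert space.

A connected graph is \emph{median} if for any three vertices exactly one
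vertex lies on a geodesic between each two of them. Such a graph is
bipartite. A subgraph is \emph{convex} if it is nonempty and contains all
geodesics between its vertices. A \emph{wall} is a class of the equivalence
relation on edges generated by `being opposite sides of a $4$-cycle'. We need
three classical facts; see \cite{BC08,vV93}.

\smallskip
(M1) Deleting a wall leaves two components, called \emph{half-spaces}, and
each edge of the wall joins them. A geodesic crosses once each wall that
separates its endpoints, and crosses no other wall.

(M2) A convex subgraph is median. The convex hull of a finite set is finite.

(M3) The Cartesian product of a median graph with an edge is median, and both
layers are convex. Gluing two median graphs along a common convex subgraph
gives a median graph in which both are convex.

\begin{definition}
A \emph{labelled graph} is a median graph with a positive rational weight $w$
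on each edge and a label $p(v)\in G_0$ on each vertex, such that $w$ is
constant on each wall, and $d(p(v),p(v'))\le w(vv')$ for each edge $vv'$. An
\emph{embedding} of labelled graphs is an isomorphism onto a convex subgraph
that preserves weights and labels.
\end{definition}

Let $\delta(v,v')$ be the sum of the weights of the walls separating $v$ from
$v'$. Following a geodesic and using (M1), we get
\begin{equation}\label{lip}
d(p(v),p(v'))\le\delta(v,v')\,.
\end{equation}

\begin{lemma}\label{fraisse}
There is a countable labelled graph $\M$ with the following \emph{extension
property}. Whenever a finite convex subgraph $A\subset\M$ is embedded into a
finite labelled graph $B$, there is an embedding $B\to\M$ identical on $A$.
\end{lemma}

\begin{proof}
Glue two labelled graphs $M,B$ along a common convex subgraph $A$. Every
$4$-cycle of the result lies in $M$ or in $B$. Otherwise it would have
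opposite vertices in $M\setminus A$ and $B\setminus A$ and the other two in
$A$, contrary to convexity. Hence the weights are constant on walls, and by
(M3) the result is a labelled graph.

There are countably many finite labelled graphs. Start with one vertex and
build finite labelled graphs $M_0\subset M_1\subset\dotsb$, each step being a
gluing as above. Arrange that every extension problem $(A,B)$ with $A$ convex
in some $M_k$ is solved at a later step. Each $M_k$ is convex in all later
graphs, so the union $\M$ is a labelled graph. A finite convex subgraph of
$\M$ is convex in some $M_k$.
\end{proof}

A \emph{lift} of $g\in G_0$ is a weight preserving automorphism $f$ of the
graph $\M$ such that $p(f(v))=gp(v)$ for all $v$.

\begin{lemma}\label{lift}
Let $A\subset\M$ be finite and convex, $g\in G_0$, and let $\eps>0$ be a
rational number with $d(gp(v),p(v))\le\eps$ for all $v\in A$. Then $g$ has a
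lift $f$ such that $\delta(f(v),v)=\eps$ for all $v\in A$, and $f(h)=h$ for
every half-space $h$ whose wall contains an edge of $A$.
\end{lemma}

\begin{proof}
Let $B=A\times\{0,1\}$. Give both layers the weights of $A$, give the edges
between the layers the weight $\eps$, and put $p(v,0)=p(v)$, $p(v,1)=gp(v)$.
Since $d$ is left-invariant, $B$ is a labelled graph. Embed it into $\M$ so
that $(v,0)=v$, and put $f(v)=(v,1)$ for $v\in A$.

Consider weight preserving isomorphisms $f:A_1\to A_2$ between finite convex
subgraphs of $\M$ with $p\circ f=gp$; we have just found one. Given a vertex
$v$, the convex hull of $A_1\cup\{v\}$ with the labels $gp$ is a finite
labelled graph, and $f^{-1}$ embeds $A_2$ into it. By the extension property,
$f$ extends to this hull. The same argument with $g^{-1}$ enlarges the range.
Going back and forth we extend $f$ to a lift of $g$.

For $v\in A$, the vertices $v,f(v)$ are joined by an edge of weight $\eps$.
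If $vv'$ is an edge of $A$, then $f(v)f(v')$ is opposite to it in a
$4$-cycle, so $f$ preserves its wall. The path $v',v,f(v)$ is a geodesic.
By (M1), $v$ and $f(v)$ lie on the same side of that wall. Hence $f$
preserves both half-spaces.
\end{proof}

Let $\W$ be the countable set of half-spaces of $\M$, and let $w(h)$ be the
weight of the wall of $h$. We identify a vertex $v$ with the point
\[
\bigl(\sqrt{w(h)}\,\One_h(v)\bigr)_{h\in\W}\in\R^\W\,.
\]
Then $\|v-v'\|^2=2\delta(v,v')$ in the norm of the real space $\ell_2(\W)$.
So $\M$ lies in a single coset $\mathcal H=o+\ell_2(\W)$, where $o$ is any
vertex. Let $P$ be the closure of $\M$ in the affine Hilbert space
$\mathcal H$. By \eqref{lip}, the labelling extends to a continuous map
\[
p:P\to\hat G\,.
\]
A permutation $\sigma\in\Sym(\W)$ acts on $\R^\W$ by
$(\sigma z)(\sigma h)=z(h)$. If it sends one point of $\mathcal H$ into
$\mathcal H$, then it acts on $\mathcal H$ as an isometry. Put
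\[
\tilde G=\{(\sigma,g)\in\Sym(\W)\times G:\ \sigma P=P,\
p(\sigma z)=gp(z)\text{ for all }z\in P\}\,.
\]
A lift of $g$ permutes the half-spaces, and this permutation $\sigma$ extends
the lift from $\M$ to $P$. Thus $(\sigma,g)\in\tilde G$.

\begin{theorem}\label{cover}
For every $g\in G$ there is $\sigma$ such that $(\sigma,g)\in\tilde G$.
\end{theorem}

\begin{proof}
Embed $\tilde G$ into the Polish group $\Sym(\W)\times\Iso(P)\times G$ by
$(\sigma,g)\mapsto(\sigma,\sigma|_P,g)$. Here the first two factors carry the
topologies of pointwise convergence. The image is closed: if
$\sigma_k\to\sigma$, then $\sigma_kz\to\sigma z$ coordinatewise, which
identifies the limit of $\sigma_k|_P$ with $\sigma|_P$. So $\tilde G$ becomes
a Polish group, and $q(\sigma,g)=g$ is a continuous homomorphism. Its image
contains $G_0$, by Lemma \ref{lift} with a one-point $A$ and a large $\eps$.

A basic neighbourhood $O$ of the identity in $\tilde G$ requires that
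$\sigma$ fix finitely many given half-spaces, that it move finitely many
given vertices only a little, and that $g$ be close to $1$. Choose a finite
convex $A$ containing these vertices and an edge from the wall of each of
these half-spaces. Lemma \ref{lift} with a small $\eps$ shows that $q(O)$
contains all elements of $G_0$ close enough to $1$. Translating, we see that
$q$ maps no nonempty open set to a nowhere dense set.

By Baire's theorem in $\tilde G$, the subgroup $q(\tilde G)$ is not meagre.
It is analytic, so it has the Baire property, and by Pettis' theorem
\cite[Sect.~9.C]{Ke95} it is open, hence closed. Being dense, it is all of
$G$.
\end{proof}

\begin{corollary}\label{kechris}
Every Polish group is a topological quotient of a closed subgroup of $U(H)$.
\end{corollary}

\begin{proof}
A continuous homomorphism of one Polish group onto another is open, so $G$ is
a quotient of $\tilde G$. The map $(\sigma,g)\mapsto\sigma|_{\mathcal H}$ is a
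topological embedding of $\tilde G$ into $\Iso(\mathcal H)$. Indeed,
$\sigma_k\to1$ pointwise on $\mathcal H$ if and only if $\sigma_k\to1$ in
$\Sym(\W)$ and $\sigma_ko\to o$; and then $g_kp(o)=p(\sigma_ko)\to p(o)$, so
$g_k\to1$. The group $\Iso(\mathcal H)$ embeds topologically into the unitary
group of the Hilbert space defined by the positive definite kernel
$\exp(-\|z-z'\|^2)$. Finally, a Polish subgroup of a Polish group is closed.
\end{proof}

\section{From orbits to hyperplanes}

\begin{definition}
An \emph{arrangement} in a Hilbert space $K$ is a nonempty countable set
$\Lambda$ of pairs $\la=(\xi,a)$, where $\xi\in K\setminus\{0\}$ and
$a\in\R$. A \emph{motion} $\eta\mapsto U\eta+b$, with $U$ unitary and
$b\in K$, acts on such pairs by
\begin{equation}\label{motion}
(\xi,a)\mapsto\bigl(U\xi,\ a+\Re\ip{b}{U\xi}\bigr)\,.
\end{equation}
Two arrangements are \emph{congruent} if a motion maps one onto the other.
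\end{definition}

One may think of $\la$ as the equation $\Re\ip\eta\xi=a$ of a real
hyperplane.

\begin{theorem}\label{arr}
Let a Polish group $G$ act continuously on a Polish space $Y$. There are
distinct nonzero vectors $\xi_m\in\ell_2$ and continuous functions
$a_m:Y\to\R$, $m\in\N$, such that the arrangements
$\Lambda_y=\{(\xi_m,a_m(y)):m\in\N\}$ and $\Lambda_{y'}$ are congruent if and
only if $y'\in Gy$.
\end{theorem}

\begin{proof}
We pass from orbits to closed sets, then to matrices, and then to
arrangements.

\emph{Closed sets.} Treat $Y$ as a topological subspace of the real space
$\ell_2(\N)$, $\N=\{1,2,\dots\}$. Let $J=\W\sqcup\N$, so that
$\mathcal H\times\ell_2(\N)\subset\R^J$ is a coset of $\ell_2(J)$. We extend
permutations of $\W$ to $J$ by the identity on $\N$.

The set $P_0=p^{-1}(G)$ is a $G_\delta$ in $P$, dense because it contains
$\M$. For $y\in Y$ define a continuous function on $P_0$ by
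\[
\phi_y(z)=p(z)^{-1}y\,,
\]
and let $C_y$ be the closure of its graph in $P\times\ell_2(\N)$. By
continuity, the fibre of $C_y$ over $z\in P_0$ is the single point
$\phi_y(z)$. We claim that
\begin{equation}\label{closed}
y'\in Gy\quad\Longleftrightarrow\quad
\sigma C_y=C_{y'}\ \text{ for some }\sigma\in\Sym(\W)\,.
\end{equation}
Let $y'=gy$, and take $(\sigma,g)\in\tilde G$ by Theorem \ref{cover}. Then
$\sigma P_0=P_0$ and $\phi_{y'}(\sigma z)=\phi_y(z)$, so
$\sigma C_y=C_{y'}$. Conversely, let $\sigma C_y=C_{y'}$. Then $\sigma$ is an
isometry of $\mathcal H$. The first projections of $C_y$ and $C_{y'}$ are
dense in $P$, so $\sigma P=P$. By Baire's theorem there is $z\in P_0$ with
$\sigma z\in P_0$. Comparing fibres we get $p(z)^{-1}y=p(\sigma z)^{-1}y'$,
which proves \eqref{closed}.

\emph{Matrices.} Let $I=\M\times\N$. For $i=(v,n)\in I$ put
$c_i(y)=(v,\phi_y(v))\in\R^J$. These points are dense in $C_y$, and each of
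them is repeated infinitely often. Let $x_y(i,j)$ be the $j$-th coordinate of
$c_i(y)$; it is continuous in $y$. For $\sigma\in\Sym(\W)$, we claim that
$\sigma C_y=C_{y'}$ if and only if there is $\tau\in\Sym(I)$ with
\begin{equation}\label{matrix}
\sum_{i,j}|x_y(i,j)-x_{y'}(\tau i,\sigma j)|^2
=\sum_i\|\sigma c_i(y)-c_{\tau i}(y')\|^2<\infty\,.
\end{equation}
If $\sigma C_y=C_{y'}$, we build $\tau$ back and forth. At step $k$ we match
the first unused index on one side (alternating the sides) with an unused
index on the other side, at distance less than $2^{-k}$. Density and the
repetitions make it possible. Conversely, \eqref{matrix} implies that
$\sigma$ preserves $\mathcal H$ and that the terms of the last sum tend to
$0$. Due to the repetitions, each point $\sigma c_i(y)$ lies in $C_{y'}$, and
each point $c_i(y')$ lies in $\sigma C_y$.

\emph{Arrangements.} Let $K$ have the orthonormal basis $e_i$, $e_j$,
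$e_{ij}$ ($i\in I$, $j\in J$). Put $r_j=2$ for $j\in\W$ and $r_j=j+2$ for
$j\in\N$. Let $\Lambda_y$ consist of the pairs
\[
(e_i,0)\,,\qquad(r_je_j,0)\,,\qquad
\bigl(e_i+e_j+e_{ij},\ x_y(i,j)\bigr)\,.
\]
Suppose that \eqref{matrix} holds. Let $U$ permute the basis according to
$\tau$ and $\sigma$, and put
$b=\sum_{i,j}\bigl(x_{y'}(\tau i,\sigma j)-x_y(i,j)\bigr)e_{\tau i,\sigma j}$.
This motion maps $\Lambda_y$ onto $\Lambda_{y'}$.

Conversely, let a motion $(U,b)$ map $\Lambda_y$ onto $\Lambda_{y'}$. Our
vectors have the norms $1$, $r_j$ and $\sqrt3$. Hence $Ue_i=e_{\tau i}$ and
$Ue_j=e_{\sigma j}$ for some $\tau\in\Sym(I)$ and $\sigma\in\Sym(\W)$. Inner
products with these vectors show that $U$ sends $e_i+e_j+e_{ij}$ to
$e_{\tau i}+e_{\sigma j}+e_{\tau i,\sigma j}$. By \eqref{motion},
$\Re\ip b{e_i}=\Re\ip b{e_j}=0$ for all $i,j$, and so
\[
x_{y'}(\tau i,\sigma j)-x_y(i,j)=\Re\ip b{e_{\tau i,\sigma j}}\,.
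\]
These numbers are square summable, which is \eqref{matrix}.
\end{proof}

\section{Squeezed states, and type $II_\infty$}

For a Borel set $B\subset\R$, let $\Gamma(B)$ be the symmetric Fock space
over $L_2(B;K)$, with the vacuum $\Om$. Disjoint unions correspond to tensor
products. The spaces $\Gamma_t=\Gamma((0,t))$ form the exponential product
system $\Gamma$, of type $I$ and index $\dim K$. We normalize the field
operators $\Phi(f)$ and the Weyl operators $D(g)$ so that $\Phi(f)$ has the
vacuum distribution $N(0,\|f\|^2)$, and
\[
D(g)^*\Phi(f)D(g)=\Phi(f)+\Re\ip fg\,,\qquad
\ip{D(g)\Om}\Om=e^{-\|g\|^2/8}\,.
\]
By Arveson's results \cite{Ar89}, \cite[Ch.~3]{Ar03}, the units of $\Gamma$
are $e^{ct}D(\One_{(0,t)}\ot b)\Om$ with $c\in\C$, $b\in K$, and its
automorphisms are exactly the families $\theta_t=\theta_{(0,t)}$, where
\begin{equation}\label{gauge}
\theta_B=e^{i\kappa\mes B}\,D(\One_B\ot b)\,\Gamma(U)\,.
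\end{equation}
Here $\kappa\in\R$, $(U,b)$ is a motion of $K$, and $\Gamma(U)$ is the second
quantization of $U$. We write $\theta\la$ for the action \eqref{motion} of
this motion. We are going to enlarge $\Gamma$ so as to make an arrangement
visible.

Let $J$ be an interval of length $2^{-n}$, $n\ge1$, and let $\la=(\xi,a)$.
Introduce the averaged field and the unitaries
\[
\Phi_J(\xi)=\Phi(2^n\One_J\ot\xi)\,,\qquad
Y_J(\la,\zeta)=\exp\bigl(i\zeta(\Phi_J(\xi)-a-n)\bigr)\,,\quad\zeta\in\R\,.
\]
The unit vector $e=2^{n/2}\One_J\ot\xi/\|\xi\|$ splits $\Gamma(J)$ into the
Fock spaces over $\C e$ and over $e^\perp$. Identify the former with
$L_2(\R,dq)$ in the standard way: $\Phi(e)$ is multiplication by $q$, and for
real $r$ the operator $D(re)$ is translation by $r$, while $D(ire)$ is
multiplication by $e^{irq/2}$. Note that $\Phi_J(\xi)=2^{n/2}\|\xi\|q$. Define
the \emph{squeezed vector}
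\[
\psi_J(\la)=\chi\ot\Om\in\Gamma(J)\,,
\]
where $\chi$ is the positive square root of the normal density under which
$\Phi_J(\xi)$ has the distribution $N(a+n,1/n)$. Up to translation, all these
objects depend on $J$ only through $n$.

\begin{lemma}\label{squeeze}
Let $J=J_n=(2^{-n},2^{-n+1})$, and let $\theta$ be as in \eqref{gauge}.

(a) $\ip{Y_J(\la,\zeta)\psi_J(\la')}{\psi_J(\la')}\to1$ as $n\to\infty$, for
all $\zeta$, if and only if $\la=\la'$.

(b) $\theta_JY_J(\la,\zeta)\theta_J^*=Y_J(\theta\la,\zeta)$.

(c) $\sum_n\bigl(1-|\ip{\theta_J\psi_J(\la)}{\psi_J(\theta\la)}|\bigr)<\infty$.
\end{lemma}

\begin{proof}
(a) Let $\la'=(\xi',a')$ and $\xi=(c+ic')\xi'+\xi''$, with $c,c'$ real and
$\xi''\perp\xi'$. In the state $\psi_J(\la')$ the observable $\Phi_J(\xi)$ is
normally distributed, with mean $c(a'+n)$ and variance
\[
c^2/n+c'^2\,n4^n\|\xi'\|^4+2^n\|\xi''\|^2\,.
\]
The convergence in question means that the variance tends to $0$ and
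$c(a'+n)-a-n\to0$. That is, $c'=0$, $\xi''=0$, $c=1$ and $a=a'$.

(b) We have $\theta_J^*\Phi_J(U\xi)\theta_J=\Phi_J(\xi)+\Re\ip b{U\xi}$.

(c) Since $\Gamma(U)\psi_J(\xi,a)=\psi_J(U\xi,a)$, we may assume $U=\One$.
Write $\One_J\ot b=(r+ir')e+g$, with $r,r'$ real and $g\perp e$. The operator
$D(re)$ shifts $\Phi_J(\xi)$ by $\Re\ip b\xi$, so it sends $\psi_J(\la)$ to
$\psi_J(\theta\la)$. Hence the modulus in (c) equals
\[
\exp\bigl(-\tfrac18r'^2\Var q-\tfrac18\|g\|^2\bigr)\,,\qquad
\Var q=\bigl(n2^n\|\xi\|^2\bigr)^{-1}.
\]
As $r'^2+\|g\|^2\le2^{-n}\|b\|^2$, this is $1-O(2^{-n})$.
\end{proof}

Given an arrangement $\Lambda$, we construct three product systems,
$X^+(\Lambda)$, $X^-(\Lambda)$ and $X^\pm(\Lambda)$. By a \emph{cell of rank
$n$} of a point $s$ we mean $s+J_n$ in the first case, $s-J_n$ in the second,
and either of the two in the third.

Let $\mathbf s=\{s_1<\dots<s_k\}\subset(0,t)$ be a finite set of \emph{marked
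points}, with labels $\boldsymbol\la=(\la_1,\dots,\la_k)\in\Lambda^k$. Take
$N$ so large that the $2^{-N}$-neighbourhoods of the marked points are
disjoint and lie in $(0,t)$. Let $B_N$ be the complement in $(0,t)$ of their
cells of rank greater than $N$, and put
\[
H_t(\mathbf s,\boldsymbol\la)=\Gamma(B_N)\ot\bigotimes_{i=1}^k\
\bigotimes_J\bigl(\Gamma(J),\psi_J(\la_i)\bigr)\,.
\]
The inner product sign denotes von Neumann's infinite tensor product over the
cells $J$ of $s_i$ of rank greater than $N$, with the indicated reference
vectors. The spaces for different $N$ are canonically identified. Define
\[
X_t=\Gamma_t\oplus\bigoplus_{k\ge1}\int^\oplus_{0<s_1<\dots<s_k<t}
N_t(\mathbf s)\,ds_1\dots ds_k\,,\qquad
N_t(\mathbf s)=\bigoplus_{\boldsymbol\la\in\Lambda^k}
H_t(\mathbf s,\boldsymbol\la)\,.
\]
If $r\in(0,t)$ is not marked, then $H_t(\mathbf s,\boldsymbol\la)$ is
canonically the tensor product of the analogous spaces for $(0,r)$ and
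$(r,t)$; just take $N$ large enough. A fixed $r$ is almost never marked, so
we obtain associative identifications $X_t=X_r\ot X_{t-r}$.

The Borel structure of the field $H_t(\mathbf s,\boldsymbol\la)$ is given by
the sections $D(f\One_{B_N})\Om\ot\bigotimes_{i,J}\psi_J(\la_i)$. Here $f$
runs over a countable dense subset of $L_2(\R;K)$, and the section is put
equal to $0$ where $N$ is not large enough. Inner products of these sections
and of their products are Gaussian integrals, Borel in the times, the marked
points and the labels. So $X$ is a product system containing $\Gamma$, and
for $\Lambda_y$ as in Theorem \ref{arr} we get a Borel family. The vectors
$\psi_J(\la)$ are built from constant functions, so reflection of $(0,t)$
gives
\begin{equation}\label{reflect}
X^+(\Lambda)^\op\cong X^-(\Lambda)\,,\qquad
X^\pm(\Lambda)^\op\cong X^\pm(\Lambda)\,.
\end{equation}

Consider a fibre $N_t(s)$ over a single marked point. For large $n$ the space
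$\Gamma(s+J_n)$ is a tensor factor of it. Call a vector $x\in N_t(s)$
\emph{$\la$-sharp} if $Y_{s+J_n}(\la,\zeta)x\to x$ as $n\to\infty$, for all
$\zeta$.

\begin{lemma}\label{sharp}
For $X^+$ and $X^\pm$, the $\la$-sharp vectors form the summand $H_t(s,\la)$
if $\la\in\Lambda$, and the zero subspace otherwise. For $X^-$, no nonzero
vector is $\la$-sharp.
\end{lemma}

\begin{proof}
A vector is sharp if and only if all its components in the summands are. Let
$x$ belong to an infinite tensor product with reference vectors $\psi_n$, and
let a unitary $Y_n$ act on the $n$-th factor. Then
$\ip{Y_nx}x-\|x\|^2\ip{Y_n\psi_n}{\psi_n}\to0$, as is seen first for finite
tensors and then by density. For $X^+$ and $X^\pm$ it remains to apply Lemma
\ref{squeeze}(a). For $X^-$ the reference vectors on $s+J_n$ are the vacua,
in which $\Phi_{s+J_n}(\xi)$ has the variance $2^n\|\xi\|^2\to\infty$.
\end{proof}

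\begin{lemma}\label{units}
In each of the three systems, all units lie in $\Gamma$.
\end{lemma}

\begin{proof}
By \eqref{reflect} it suffices to treat $X^+$ and $X^\pm$. Let $x$ be a unit,
and let $x^k_t$ be the component of $x_t$ with $k$ marked points. Then
\[
x^0_{s+t}=x^0_sx^0_t\,,\qquad x^1_{s+t}=x^1_sx^0_t+x^0_sx^1_t\,.
\]
Assume that $x^1_t\ne0$ for some $t$. For almost all $s$ we have
$x^1_t(s)=x^1_r(s)\ot x^0_{t-r}$ for all rational $r\in(s,t)$. Choose such an
$s$ and $\la=(\xi,a)\in\Lambda$ for which the component $x'$ of $x^1_t(s)$ in
$H_t(s,\la)$ is nonzero. It splits off the factors $x^0_{t-r}$ in the same
way. In particular, $x^0$ is nonzero, so it is a unit of $\Gamma$. Therefore
in the state $x'/\|x'\|$ the observable $\Phi_{s+J_n}(\xi)$ is normal with
variance $2^n\|\xi\|^2$. Thus $x'$ is not $\la$-sharp, contrary to Lemma
\ref{sharp}.

So $x^1=0$. Cut $(0,t)$ into $n$ equal parts and project $x_t$ onto the
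configurations with at most one marked point in each part. We get
$(x^0_{t/n}+x^1_{t/n})^n=x^0_t$. The projections converge strongly to $\One$,
and hence $x_t=x^0_t$.
\end{proof}

\begin{theorem}\label{X}
Let $\Lambda,\Lambda'$ be arrangements in $K$, and let $X$ stand for $X^+$ or
for $X^\pm$. Then $X(\Lambda)\cong X(\Lambda')$ if and only if $\Lambda$ and
$\Lambda'$ are congruent. The system $X^\pm(\Lambda)$ is symmetric, and
$X^+(\Lambda)$ is not.
\end{theorem}

\begin{proof}
Let $\theta\Lambda=\Lambda'$, with $\theta$ as in \eqref{gauge}. For a cell
$J$ of rank $n$ choose $c_n(\la)$ of modulus $1$ such that
$\ip{c_n(\la)\theta_J\psi_J(\la)}{\psi_J(\theta\la)}\ge0$. By Lemma
\ref{squeeze}(c), the infinite tensor product of the operators
$c_n(\la)\theta_J$ is a unitary between the infinite products with reference
vectors $\psi_J(\la)$ and $\psi_J(\theta\la)$. Let $\epsilon\in\{1,2\}$ be the
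number of cells of each rank at a point. The unitaries
\[
\Bigl(\prod_{i}\prod_{n\le N}c_n(\la_i)^\epsilon\Bigr)\,
\theta_{B_N}\ot\bigotimes_{i,J}c_{\operatorname{rank}J}(\la_i)\theta_J\ :\
H_t(\mathbf s,\boldsymbol\la)\to H_t(\mathbf s,\theta\boldsymbol\la)
\]
do not depend on $N$, are Borel, and respect the factorizations. They form an
isomorphism $X(\Lambda)\to X(\Lambda')$.

Conversely, let $u$ be an isomorphism between any two of the systems
constructed over $K$. By Lemma \ref{units}, $\Gamma$ is the subsystem
generated by the units, so $u$ restricts to an automorphism $\theta$ of
$\Gamma$. Hence $u_t$ intertwines the projections onto
$X_r\ot\Gamma_{r'-r}\ot X_{t-r'}$. Such a projection is multiplication by the
indicator of the event `no marked point lies in $(r,r')$'. Countably many of
these events separate the finite sets $\mathbf s$, so they generate the
diagonal algebra. Therefore $u_t$ is a direct integral of unitaries
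$u_t(\mathbf s)$ between the fibres $N_t(\mathbf s)$.

The relation $u_1=u_r\ot u_{1-r}$ gives, for almost all $s\in(0,1)$,
\[
u_1(s)=u_r(s)\ot\theta_{(r,1)}\quad\text{for all rational }r\in(s,1)\,.
\]
Fix such an $s$. For large $n$ the interval $s+J_n$ lies in some $(r,1)$, and
by Lemma \ref{squeeze}(b),
\[
u_1(s)\,Y_{s+J_n}(\la,\zeta)\,u_1(s)^*=Y_{s+J_n}(\theta\la,\zeta)\,.
\]
So $u_1(s)$ maps the $\la$-sharp vectors onto the $\theta\la$-sharp vectors,
for every pair $\la$. If $u:X(\Lambda)\to X(\Lambda')$, then Lemma
\ref{sharp} gives $\la\in\Lambda\Leftrightarrow\theta\la\in\Lambda'$. The same
lemma shows that $X^+(\Lambda)\not\cong X^-(\Lambda)$. The statements on
symmetry now follow from \eqref{reflect}.
\end{proof}

Together with Theorem \ref{arr} and Lemma \ref{units}, this yields the first
instance of the main result.

\begin{corollary}\label{IIinf}
The symmetric product systems of type $II_\infty$ form a complete class, and
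so do the asymmetric ones.
\end{corollary}

\section{Local time}

The construction of this section, and its use for transferring the
classification problem to type $II$, are due to Liebscher
\cite[Sect.~6]{Li09}. We need to control it in the presence of an extra
tensor factor, so we set up an explicit version and prove all that is used.

Let $\Pi(dy)=\pi(y)\,dy$ on $(0,\infty)$, where $\pi(y)=\frac12y^{-3/2}$; thus
$\Pi((\eps,\infty))=\eps^{-1/2}$. For $\ell>0$, let $P_\ell$ be the law of the
Poisson point process $\om$ on $(0,\ell)\times(0,\infty)$ with intensity
$dx\,\Pi(dy)$. A \emph{cluster} is a pair $c=(\ell,\om)$, and clusters carry
the $\sigma$-finite measure $m(dc)=d\ell\,P_\ell(d\om)$. For almost every
cluster, the atoms $(x,y)$ have distinct $x$, the sum $|c|$ of all their $y$
is finite, and by the strong law of large numbers
\begin{equation}\label{lln}
\sqrt\eps\;\#\{(x',y)\in\om:x'\le x,\ y>\eps\}\to x
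\quad(\eps\to0)\quad\text{for all }x\in[0,\ell]\,.
\end{equation}
We discard all other clusters. Let $S(x)$ be the sum of $y$ over the atoms
$(x',y)$ with $x'\le x$. Removing the intervals $(S(x-),S(x))$ from $[0,|c|]$
leaves a compact set $Z(c)$ of measure zero; it is the closed range of a
stable subordinator run for the time $\ell$. Its gaps correspond to the atoms
and have the lengths $y$. By \eqref{lln}, the set $Z(c)$ determines $c$.

Two clusters can be joined across a gap of length $y$:
\[
c*_yc'=\bigl(\ell+\ell',\ \om+\delta_{(\ell,y)}+\om''\bigr)\,,
\]
where $\om''$ is $\om'$ shifted by $\ell$ in the first coordinate. Mecke's
formula \cite[Th.~4.1]{LP18}, with independence of the Poisson process on the
two sides of an atom, gives for measurable $h\ge0$
\begin{equation}\label{mecke}
\int m(dc)\sum_{c=c_1*_yc_2}h(c_1,y,c_2)
=\iiint h(c_1,y,c_2)\,m(dc_1)\,\Pi(dy)\,m(dc_2)\,.
\end{equation}
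The sum has one term for each atom of $c$.

Let $\cZ_t$ consist of a point $\emptyset$ and all pairs $z=(a,c)$ with
$0<a<t-|c|$. Equip it with the measure $\mu_t=\delta_\emptyset+da\,m(dc)$.
Put $Z(z)=a+Z(c)\subset(0,t)$ and $\ell(z)=\ell$; for $z=\emptyset$ put
$Z(z)=\emptyset$ and $\ell(z)=0$. The set $Z=Z(z)$ determines $z$. Due to the
integration over $a$, it almost never contains a given point.

For almost all $z\ne\emptyset$, the number $M_n$ of dyadic intervals of
length $2^{-n}$ that meet $Z$ satisfies
\begin{equation}\label{count}
0<\liminf_n2^{-n/2}M_n\le\limsup_n2^{-n/2}M_n<\infty\,.
\end{equation}
Indeed, let $n(\eps)\sim\ell\eps^{-1/2}$ be the number of gaps longer than
$\eps$. The left endpoints of the gaps longer than $2^{-n}$ lie in distinct
dyadic intervals, which gives the lower bound. The $\delta$-neighbourhood of
$Z$ has measure at most $2\delta+\int_0^{2\delta}n(\eps)\,d\eps=O(\sqrt\delta)$,
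which gives the upper bound.

For $z\in\cZ_s$ and $z'\in\cZ_t$, let $zz'\in\cZ_{s+t}$ correspond to the set
$Z(z)\cup(s+Z(z'))$. If $z=(a,c)$ and $z'=(a',c')$, this means
\begin{equation}\label{concat}
zz'=(a,c*_yc')\,,\qquad y=s-a-|c|+a'\,.
\end{equation}
In this case put $\rho(z,z')=\pi(y)$; if $z$ or $z'$ is empty, put
$\rho(z,z')=1$. The map $(z,z')\mapsto zz'$ is injective and sends
$\rho\cdot(\mu_s\times\mu_t)$ to $\mu_{s+t}$. This is clear on the part where
$z$ or $z'$ is empty. On the remaining part, apply \eqref{mecke} to the gap
containing the point $s$, and change the variable $y$ to $a'$.

Given a product system $E$, put $E_0=\C$ and
\[
F(E)_t=\int^\oplus_{\cZ_t}E_{\ell(z)}\,\mu_t(dz)\,,\qquad
(ff')(zz')=\rho(z,z')^{-1/2}f(z)f'(z')\,.
\]
Since $\ell(zz')=\ell(z)+\ell(z')$, the multiplication defines unitaries. It
is associative, because $\rho(z,z')\rho(zz',z'')$ and
$\rho(z',z'')\rho(z,z'z'')$ are both equal to the product of $\pi(y)$ over
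the gaps between consecutive nonempty members of the triple. All $\cZ_t$ are
subsets of one measure space, $\cZ_\infty$. Restricting a total sequence of
sections over $\cZ_\infty$ gives the Borel structure, and the multiplication
is Borel by Fubini's theorem. So $F(E)$ is a product system, and $F$ sends
Borel families to Borel families.

An isomorphism $\theta:E\to E'$, applied in each fibre, induces an
isomorphism $F(\theta):F(E)\to F(E')$. Reflection of $(0,t)$ preserves
$\mu_t$, $\rho$ and $\ell$, and reverses the products $zz'$. Therefore
\begin{equation}\label{Fop}
F(E)^\op\cong F(E^\op)\,.
\end{equation}
The indicator of the point $\emptyset$ is a unit of $F(E)$, denoted by
$\Om$.

\section{Calculating the isomorphisms}

Let $T$ be a product system. A finite union $D\subset(0,1)$ of intervals
determines a tensor factor of $T_1$; let $\A_D\subset\B(T_1)$ be the algebra
of operators acting on that factor. Following Tsirelson \cite[Sect.~2]{Ts03},
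we call a sequence $(D_n)$ \emph{infinitesimal} if
\[
\sup_{A\in\A_{D_n},\ \|A\|\le1}|\tr(AR)|\to0
\]
for each trace-class $R$ with $\tr R=0$. In that case, a weak limit of a
bounded sequence $A_n\in\A_{D_n}$ must be a scalar.

\begin{definition}
A sequence $(D_n)$ is \emph{sparse} if, for some $\gamma<1$, the set $D_n$ is
a union of $O(2^{\gamma n})$ dyadic intervals of length $2^{-n}$. A product
system is \emph{mild} if all sparse sequences are infinitesimal for it.
\end{definition}

\begin{lemma}\label{mild}
The trivial system and the exponential systems are mild and symmetric. There
is also a mild symmetric system of type $III$.
\end{lemma}

\begin{proof}
In an exponential (or the trivial) system, let $Q_n\in\A_{D_n}$ be the
projection onto the vacuum over $D_n$. Then $Q_n\to\One$ strongly, since
$\mes D_n\to0$. For $A\in\A_{D_n}$ with $\|A\|\le1$ we have $Q_nAQ_n=cQ_n$,
$|c|\le1$. Hence $|\tr(AR)|\le\|R-Q_nRQ_n\|_1+|\tr(Q_nR)|\to0$. Symmetry
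comes from the reflection of time.

For type $III$ we take Tsirelson's off-white noise with the spectral density
$\beta(k)=1/\ln(e+k)$, $k\ge0$. The following is proved in
\cite[Sect.~9--10]{Ts03}. If $\beta>0$ is continuously differentiable, tends
to $0$, and satisfies $\int_0^\infty|(\ln\beta)'(k)|^2k\,dk<\infty$, then it
defines a product system of type $III$. Our $\beta$ meets these conditions.
The system arises from the spaces $G_D$, the closures of the real spaces
$L_2(D)$ in the norm $\bigl(\int_0^\infty|\hat f(k)|^2\beta(k)\,dk\bigr)^{1/2}$.
Reflection of time preserves this norm, so the system is symmetric.

By \cite[Th.~11.3 and Sect.~13]{Ts03}, a sequence $(D_n)$ is infinitesimal if
and only if (i) every vector of $G_{(0,1)}$ is a limit of vectors from
$G_{(0,1)\setminus D_n}$, and (ii) every bounded sequence of vectors from
$G_{D_n}$ tends weakly to $0$. Condition (i) holds whenever $\mes D_n\to0$,
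since the norm is dominated by the $L_2$ norm. Further, $\beta$ decreases and
$k^2\beta(k)$ increases. In this situation it is proved in
\cite[Sect.~13]{Ts03} that (ii) holds if, for some $\delta_n\to0$, the measure
of the $\delta_n$-neighbourhood of $D_n$ is $o(\beta(1/\delta_n))$. For a
sparse sequence and $\delta_n=2^{-n}$, this measure is
$O(2^{(\gamma-1)n})$, while $\beta(2^n)$ is of order $1/n$.
\end{proof}

For a finite union of intervals $D\subset(0,t)$, let $Q(D)$ be the operator
of multiplication by the indicator of $\{Z\cap D=\emptyset\}$, on $F(E)_t$ or
on $F(E)_t\ot T_t$. It acts only on the tensor factor determined by $D$. If
$D$ is an interval, it projects the corresponding factor of $F(E)$ onto
$\C\Om$.

\begin{lemma}\label{embed}
Let $S$ be mild, and let $E,T$ be arbitrary. Then every embedding
$V:S\to F(E)\ot T$ takes values in $\Om\ot T$.
\end{lemma}

\begin{proof}
Fix $k\ge0$ and put $I=(0,2^{-k})$. For $n>k$, form a random set $D_n$ by
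keeping each dyadic interval of length $2^{-n}$ inside $I$ with probability
$2^{-n/4}$, independently. By Markov's inequality and the Borel--Cantelli
lemma, $D_n$ almost surely consists of at most $2^{7n/8}$ intervals for large
$n$. For $\mu_1$-almost all $z$ such that $Z$ meets $I$, the estimate
\eqref{count} applies to $Z\cap I$. So $D_n$ misses $Z$ with probability at
most $\exp(-\mathrm{const}\cdot2^{n/4})$, which is summable. By Fubini's
theorem we can fix a sparse sequence $(D_n)$ such that almost every $Z$
meeting $I$ meets $D_n$ for all large $n$. Then $Q(D_n)\to Q(I)$ strongly.

The operator $V_1$ is a tensor product of isometries along any partition of
$(0,1)$ into intervals. Therefore $V_1^*Q(D_n)V_1$ belongs to the algebra
$\A_{D_n}$ of $S$. Since $S$ is mild, $V_1^*Q(I)V_1$ is a scalar $c_k$. In
other words, for $t=2^{-k}$, the compression by $V_t$ of the projection onto
$\Om_t\ot T_t$ is $c_k$. It follows that $V_1^*Q(I')V_1=c_k$ for every dyadic
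interval $I'$ of length $2^{-k}$, and that $c_0=c_k^{2^k}$. Also, $c_k\to1$,
because $Q((0,2^{-k}))\to\One$ strongly. Hence $c_0>0$.

Take a unit vector $x\in S_1$ and the probability measure
$\|(V_1x)(z)\|^2\mu_1(dz)$. With respect to it,
\[
\Ex M_k=2^k(1-c_k)\le-\ln c_0\quad\text{for all }k\,.
\]
By \eqref{count} and Fatou's lemma, $Z=\emptyset$ almost surely. Thus
$V_1S_1\subset\Om_1\ot T_1$. The same for $t<1$ follows from
$V_1=V_t\ot V_{1-t}$, and for all $t$ by taking products.
\end{proof}

\begin{lemma}\label{poisson}
Let $\ell>0$ and let $\phi(\om)$ be a bounded measurable function. Suppose
that, for some measurable $\psi$,
\[
\phi(\om+\delta_{(x,y)})=\psi(x,\om)\quad
\text{almost everywhere for }dx\,\Pi(dy)\,P_\ell(d\om)\,.
\]
Then $\phi$ is $P_\ell$-almost surely constant.
\end{lemma}

\begin{proof}
We may assume that $\phi$ is real. Let
$\nabla_b\phi(\om)=\phi(\om+\delta_b)-\phi(\om)$ for $b=(x,y)$, and let $\nu$
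be the intensity measure. By the Fock space representation
\cite[Sect.~18.1]{LP18},
\[
\Var\phi=\sum_{n\ge1}\frac1{n!}\int
\bigl(\Ex\,\nabla_{b_1}\dots\nabla_{b_n}\phi\bigr)^2\,
\nu(db_1)\dots\nu(db_n)\,.
\]
By Mecke's formula, adding finitely many $\nu$-generic atoms to $\om$ keeps
it outside any given $P_\ell$-null set. Hence the hypothesis shows that the
$n$-th integrand coincides almost everywhere with a function independent of
$y_1$. It is integrable and $\Pi$ is infinite, so it vanishes.
\end{proof}

\begin{theorem}\label{rigid}
Let $T$ be mild, and let $E,E'$ be arbitrary. Then every isomorphism
$u:F(E)\ot T\to F(E')\ot T$ has the form $F(\theta)\ot w$, where
$\theta:E\to E'$ is an isomorphism and $w$ is an automorphism of $T$.
\end{theorem}

\begin{proof}
Lemma \ref{embed}, applied to the restrictions of $u$ and $u^{-1}$ to
$\Om\ot T$, shows that $u$ restricts to an automorphism $w$ of
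$\Om\ot T\cong T$. Composing with $\One\ot w^{-1}$, we may assume that $u$ is
the identity on $\Om\ot T$. Then $u_t$ intertwines the projections $Q(I)$ for
all intervals $I$. Countably many events $\{Z\cap I=\emptyset\}$ separate the
points of $\cZ_t$. Hence $u_t$ is a direct integral of unitaries
\[
u_t(z):E_{\ell(z)}\ot T_t\to E'_{\ell(z)}\ot T_t\,.
\]

\emph{Removing $T$.} Let $I$ be a dyadic interval, and let $A$ belong to the
algebra $\A_I$ of $T$. Split $u_1$ at the endpoints of $I$. The factor over
$I$ is the identity on $\Om\ot T$, so $u_1$ intertwines $Q(I)\ot A$.
Consequently, for almost all $z$, the unitary $u_1(z)$ intertwines
$\One\ot\A_I$ for all dyadic $I$ disjoint from $Z$. (Use countably many
generators of each $\A_I$.)

These algebras generate $\B(T_1)$. Indeed, let $D_n$ be the union of the
dyadic intervals of length $2^{-n}$ that meet $Z$. An operator commuting with
all our algebras lies in every $\A_{D_n}$. The sequence $(D_n)$ is sparse by
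\eqref{count}, so the operator is a scalar. Thus $u_1$ intertwines
$\One\ot\B(T_1)$. By multiplicativity, $u_t$ intertwines $\One\ot\B(T_t)$ for
$t<1$, and then for all $t$. So $u=u'\ot\One$, where $u':F(E)\to F(E')$ is an
isomorphism fixing $\Om$. We drop $T$ and write $u$ for $u'$.

\emph{Removing the position.} For all $s,t$ we have
\begin{equation}\label{mult}
u_{s+t}(zz')=u_s(z)\ot u_t(z')\quad\text{for almost all }(z,z')\,,
\end{equation}
and $u_t(\emptyset)=1$. Taking $z'=\emptyset$ we see that each $u_t$ is,
almost everywhere, the restriction of a single measurable function $u(a,c)$.
Taking $z=\emptyset$ we get $u(s+a,c)=u(a,c)$ almost everywhere, for each
$s>0$. By Fubini's theorem, $u(a,c)=v(c)$ almost everywhere, for some Borel
family of unitaries $v(c):E_\ell\to E'_\ell$.

Now take nonempty $z,z'$ in \eqref{mult}, and use $a,c,y,c'$ of
\eqref{concat} as variables. For given $c,y,c'$ and large integers $s,t$, the
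admissible values of $a$ fill an interval of positive length. Therefore
\begin{equation}\label{join}
v(c*_yc')=v(c)\ot v(c')\quad
\text{almost everywhere for }m\times\Pi\times m\,.
\end{equation}

\emph{Removing the gaps.} The right-hand side of \eqref{join} does not
contain $y$. So, for almost every $\ell$, each matrix coefficient of the
function $\om\mapsto v(\ell,\om)$ satisfies the hypothesis of Lemma
\ref{poisson}. Hence $v(\ell,\om)=v(\ell)$ almost everywhere, where
$v(\ell)=\int v(\ell,\om)\,P_\ell(d\om)$. By \eqref{mecke}, the preimage of an
$m$-null set under the joining map is null. Thus \eqref{join} becomes
$v(\ell+\ell')=v(\ell)\ot v(\ell')$ for almost all $(\ell,\ell')$. Lemma
\ref{ae} gives an isomorphism $\theta:E\to E'$ equal to $v$ almost
everywhere, and $u=F(\theta)$.
\end{proof}

\section{All types}

\begin{theorem}\label{main}
For each of the types $II_0,II_1,\dots,II_\infty$ and $III$, the symmetric
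product systems of that type form a complete class (in the sense of
Definition \ref{complete}), and so do the asymmetric ones.
\end{theorem}

\begin{proof}
Choose $T$ by Lemma \ref{mild}: trivial for $II_0$, exponential of index $n$
for $II_n$, and of type $III$ for $III$. Let $E$ be any product system. A
normalized unit is the same as an embedding of the trivial system. So, by
Lemma \ref{embed}, all units of $F(E)\ot T$ lie in the proper subsystem
$\Om\ot T$. Hence $F(E)\ot T$ has the required type. By Theorem \ref{rigid},
\begin{equation}\label{iff}
F(E)\ot T\cong F(E')\ot T\quad\Longleftrightarrow\quad E\cong E'\,.
\end{equation}
By \eqref{Fop} and the symmetry of $T$, the opposite of $F(E)\ot T$ is
isomorphic to $F(E^\op)\ot T$. So \eqref{iff} shows that $F(E)\ot T$ is
symmetric if and only if $E$ is.

Given a continuous action of a Polish group on a Polish space $Y$, take the
arrangements $\Lambda_y$ of Theorem \ref{arr}. By Theorem \ref{X} and
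\eqref{iff}, each of the Borel families
\[
\bigl(F(X^\pm(\Lambda_y))\ot T\bigr)_{y\in Y}\,,\qquad
\bigl(F(X^+(\Lambda_y))\ot T\bigr)_{y\in Y}
\]
reduces the orbit equivalence relation to isomorphism. The first consists of
symmetric systems, and the second of asymmetric ones.
\end{proof}

For the trivial group acting on $\R$, the theorem gives back the continua of
\cite[Sect.~6, 7, 13]{Ts03}. By Theorem \ref{upper}, no relation beyond those
reducible to orbit equivalence relations can be reached. Type $I$ has to be
excluded, since there the index is a complete invariant.

\begin{corollary}\label{conseq}
Cocycle conjugacy of $E_0$-semigroups on $\B(H)$ is a complete orbit
equivalence relation. The same holds for its restriction to a suitable Borel
family within any of the classes of Theorem \ref{main}. Each of these
relations

(a) is Borel bireducible with isomorphism of separable $C^*$-algebras, and
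with homeomorphism of compact metrizable spaces;

(b) is a complete analytic set of pairs, and so is not Borel;

(c) is not Borel reducible to isomorphism of countable structures.
\end{corollary}

\begin{proof}
Apply Theorem \ref{main} to a complete orbit equivalence relation; such
relations exist \cite{BK96}. Then use Lemma \ref{param} and Theorem
\ref{upper}. The two relations in (a) are complete orbit equivalence
relations by \cite{EFP13,Sa16} and \cite{Zi16}. For (b), our relations are
analytic by Theorem \ref{upper}, and isomorphism of countable graphs is an
orbit equivalence relation that is complete analytic \cite{FS89}. For (c),
the orbit equivalence relation of a turbulent action is not reducible to
isomorphism of countable structures \cite{Hj00}.
\end{proof}

This settles Arveson's classification problem in the negative for Borel
invariants of the kinds just listed: neither numbers nor countable structures
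can classify $E_0$-semigroups of any one type other than $I$.

\end{document}
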